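\documentclass{amsart}
\usepackage{amssymb}
\title[Multiplicity two in a parabolic Bernoulli problem]{Multiplicity two and partial regularity in a parabolic free boundary problem of Bernoulli type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification.} Primary 35R35, Secondary 35K55, 35B25.}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\Z{{\mathcal Z}}
\def\LL{{\mathcal L}}
\def\Q{{\mathcal Q}}
\def\A{{\bf A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

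\begin{document}
\begin{abstract}
Limits of the equation $\Delta u_\varepsilon-\partial_tu_\varepsilon=\beta_\varepsilon(u_\varepsilon)$ formally solve
$$\Delta u-\partial_tu=0\text{ in }\{u>0\},\qquad |\nabla u|=1\text{ on }\partial\{u>0\},$$
but they may have points of multiplicity two, at which $u$ resembles a wedge $\theta|x_n|$. We prove a regularity theorem at such points: if the rescalings of $u$ converge at a power rate to a wedge of slope $0<\theta<1$, then $u$ is the modulus of a caloric function in a backward neighborhood.

We deduce that in every dimension $n\ge2$, and for {\em every} limit whose initial datum has Lipschitz constant at most $1$, the topological free boundary is a regular hypersurface outside a {\em closed} set of parabolic Hausdorff dimension at most $n$. For arbitrary Lipschitz data the same bound holds apart from the points with blow-up limit $|x\cdot e|$. No stability, monotonicity or non-degeneracy is assumed. The proof shows that the energy of the necks joining the two sides of a wedge is, in an inhomogeneous blow-up limit, a supersolution of a parabolic inequality.
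\end{abstract}
\maketitle

\section{Introduction}
The parabolic free boundary problem
\begin{equation}\label{bernoulli}
\Delta u-\partial_tu=0\text{ in }\{u>0\},\qquad |\nabla u|=1\text{ on }\partial\{u>0\}
\end{equation}
describes a premixed flame whose activation energy is infinite \cite{BL}. It is the formal limit as $\varepsilon\to0$ of
\begin{equation}\label{perturb}
\Delta u_\varepsilon-\partial_tu_\varepsilon=\varepsilon^{-1}\beta(u_\varepsilon/\varepsilon),
\end{equation}
where $\beta\in C^1_0([0,1])$ is positive in $(0,1)$ and has integral $1/2$. Classical solutions become singular in finite time, and limits of \eqref{perturb} need not be unique \cite{PY}. One would therefore like to know what the free boundary of an {\em arbitrary} limit looks like.

For stationary energy minimizers, H.W. Alt and L.A. Caffarelli \cite{AC} proved that the free boundary is regular outside a closed null set. In the time-dependent case, L.A. Caffarelli and J.L. V\'azquez \cite{CV} obtained uniform estimates, and convergence to a weak solution for a class of receding flames; see also \cite{CLW}. G.S. Weiss \cite{W} showed that all limits are solutions in the sense of domain variations. He found that the measure $\Delta u-\partial_tu$ is carried by three kinds of points: those where $u$ blows up to a half-plane solution, those where it blows up to a wedge $\theta|x\cdot e|$ with $0<\theta\le1$, and degenerate points. J. Andersson and G.S. Weiss \cite{AW} proved that the free boundary is regular near points of the first kind. Their theorem says nothing about the closed set that remains, which contains all wedges and can be as large as the free boundary itself.

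More recently, D. Kriventsov and G.S. Weiss \cite{KW} proved in the stationary case that the whole free boundary is rectifiable and of locally finite measure. Perron's extremal stationary solutions are studied in \cite{AFS}, and Type I singularities of classical flows in \cite{LMZ}. For stable stationary solutions in dimensions three and four, necks near a wedge are analyzed in \cite{CFFS,FS}. To our knowledge no regularity theorem at wedge points is available for general limits of \eqref{perturb}.

There is a genuine obstruction. For each $\theta\in(0,1)$ there is a classical stationary solution in the plane whose zero set is a periodic row of holes and whose blow-down is $\theta|x_2|$ (\cite{BSS}; see also \cite{KW}). Closeness to a wedge therefore does not imply regularity. The question is whether smaller and smaller holes can accumulate on a large set of wedge points.

Our first result, Theorem \ref{wedge}, is local. It states that if $0<\theta<1$ and
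$$u(rx,r^2t)/r-\theta|x_n|=O(r^{\alpha_0})\quad\text{locally uniformly in }\{t<0\}$$
for some $\alpha_0>0$, then there are no holes at all near the origin:
$$u=|h|\quad\text{in }\{|x|^2<-t<r_0^2\},$$
where $h$ is caloric and $0<|\nabla h|<1$.

Our main result, Theorem \ref{main}, concerns an arbitrary limit $u$ of \eqref{perturb} with compactly supported Lipschitz initial datum $u^0$. If $|\nabla u^0|\le1$, then
$$\partial\{u>0\}={\mathcal R}\cup{\mathcal W}\cup\Sigma .$$
Here ${\mathcal R}$ is the regular set of \cite{AW}, near each point of ${\mathcal W}$ the solution is the modulus of a caloric function with non-vanishing gradient, and $\Sigma$ {\em is closed and has parabolic Hausdorff dimension at most $n$}. A space-time hypersurface has dimension $n+1$. In particular, at almost every time the front is regular outside a closed set of dimension at most $n-2$ (Corollary \ref{slices}).

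For steeper initial data the dimension bound holds for $\Sigma\setminus\Sigma_1$, where $\Sigma_1$ consists of the points with blow-up limit $|x\cdot e|$. These occur only before the time $\|u^0\|_\infty^2$, and we do not estimate their size. For local solutions, neither the number $n$ nor the exclusion of $\Sigma_1$ can be improved (Remark \ref{sharp}).

The proof exploits a discrepancy of scaling, an idea that appears in a different form in \cite{AW}. A smooth perturbation of a wedge changes the tangential Dirichlet energy quadratically in its size, whereas a row of necks changes it linearly. We compare $u$ with exact solutions $|h|$, remove the smooth part of the difference, and normalize. What survives is a measure $m$ on a hyperplane. The main point, Proposition \ref{super}, is that $m$ is a {\em supersolution} of a parabolic inequality: neck energy spreads forward in time and cannot decay at small scales. A point selection argument turns this property of the limit into the exact absence of necks.

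The rate needed in Theorem \ref{wedge} is obtained outside a set of dimension $n$ in Section \ref{decay}. There we use the frequency formula at points of highest density \cite{W2,VW,KW} and a counting of scales in the manner of \cite{CN}. Points of lower density are treated by dimension reduction (cf.\ \cite{Wh}). The result is a time-dependent free boundary counterpart of the recent almost everywhere regularity theorem for stationary integral varifolds \cite{O}, which we do not use.

\section{Notation}
Throughout, $n\ge2$. We write $X=(x,t)$, $x=(x',x_n)$, $\Pi=\{x_n=0\}\subset\R^{n+1}$ and $Q_r(X)=B_r(x)\times(t-r^2,t+r^2)$. The symbols $\nabla$, $\nabla'$ and $\D=(\nabla,\partial_t)$ denote the gradients in $x$, in $x'$ and in $(x,t)$, and $u_n=\partial_nu$, $u_t=\partial_tu$. Unless indicated otherwise, integrals are over space-time. Lipschitz continuity and the Hausdorff dimension $\dim$ refer to the parabolic distance $\max(|x-y|,|t-s|^{1/2})$.

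For $X_0=(x_0,t_0)$ we put $u_{X_0,r}(x,t)=u(x_0+rx,t_0+r^2t)/r$ and
$$\tau=t_0-t,\qquad G_{X_0}=(4\pi\tau)^{-n/2}e^{-|x-x_0|^2/4\tau},\qquad \Z_{X_0}u=(x-x_0)\cdot\nabla u-2\tau u_t-u,$$
$$\langle f\rangle_{X_0,r}=\frac1{3r^2}\int_{\{r^2<\tau<4r^2\}}f\,G_{X_0}.$$
Note that $\langle1\rangle_{X_0,r}=1$. We omit the center when it is the origin or is clear from the context.

\section{Notion of solution and preliminaries}
\begin{definition}\label{solution}
A pair $(u,\chi)$ is a {\em solution} in an open set $\Omega\subset\R^{n+1}$ if:

1) $u\ge0$ is locally Lipschitz and caloric in $\{u>0\}$, and $u_t\in L^2_{\rm loc}$. The function $\chi$ takes values in $\{0,1\}$ and equals $1$ a.e.\ in $\{u>0\}$.

2) For all $\xi\in C_0^\infty(\Omega;\R^n)$,
\begin{equation}\label{S}
\int(|\nabla u|^2+\chi)\dv\xi-2\nabla u\cdot D\xi\nabla u-2u_t\nabla u\cdot\xi=0 .
\end{equation}

3) For all non-negative $\varphi\in C_0^\infty(\Omega)$,
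\begin{equation}\label{E}
\int(|\nabla u|^2+\chi)\varphi_t-2u_t\nabla u\cdot\nabla\varphi-2u_t^2\varphi\ge0 .
\end{equation}
\end{definition}
We write $b=1-\chi$. A solution is subcaloric, and $\nabla u=0$ a.e.\ in $\{b=1\}$. Testing the heat equation with multiples of $(u-\delta)^+$ and letting $\delta\to0$ gives
\begin{equation}\label{O}
(\Delta-\partial_t)u^2=2|\nabla u|^2 .
\end{equation}

\begin{remark}\label{oneD}
Suppose that $u$ depends only on $x_n$ in a cylinder. By \eqref{S}, $u_n^2+b$ depends only on $t$. If $u\not\equiv0$, this function is constant, and the constant is $1$ unless $\chi\equiv1$. If $u\equiv0$, then $\chi$ is a function of $t$, which is non-increasing by \eqref{E}.
\end{remark}

Let the initial data $u^0_\varepsilon\ge0$ of \eqref{perturb} be bounded in $C^{0,1}(\R^n)$, be supported in a fixed ball, and converge in $H^1$ to $u^0$. By \cite{CV,W}, along a subsequence $u_\varepsilon\to u$ locally uniformly, $\nabla u_\varepsilon\to\nabla u$ and $\partial_tu_\varepsilon\rightharpoonup u_t$ in $L^2_{\rm loc}$, and $2\int_0^{u_\varepsilon/\varepsilon}\beta\to\chi\in\{0,1\}$ in $L^1_{\rm loc}$. We call any such pair a {\em limit}. It is a solution in $\R^n\times(0,\infty)$; inequality \eqref{E} comes from the energy identity for \eqref{perturb} by lower semicontinuity. Moreover $u$ is Lipschitz up to $t=0$, $u\le e^{t\Delta}u^0$ and $\nabla u\in L^2$. We use the following known results.

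\begin{theorem}\label{known}
Let $(u,\chi)$ be a limit.

{\rm a) (\cite[Theorem 5.2]{W})} For $t_0>4r^2$ set $H(r)=\langle u^2/2\tau\rangle_{X_0,r}$ and $\Psi(r)=\langle|\nabla u|^2+\chi\rangle_{X_0,r}-H(r)$. Then
\begin{equation}\label{mon}
r\Psi'(r)\ge\langle(\Z u)^2/\tau\rangle_r .
\end{equation}

{\rm b) (\cite[Lemma 8.2]{AW})} At every free boundary point with $t>0$, the limit superior of $|\nabla u|$ from within $\{u>0\}$ is at most $1$.

{\rm c) (\cite[Theorem 8.4]{AW})} There is $c_*>0$ with the following property. Let $e$ be a unit vector. Suppose that $(x_0,t_0+\rho^2)\in\partial\{u>0\}$, that $|\nabla u|\le1+c_*^3$ in $Q_\rho(X_0)$, and that $u=\chi=0$ in $Q_\rho(X_0)\cap\{(x-x_0)\cdot e\ge c_*\rho\}$. Then $\partial\{u>0\}$ is in $Q_{\rho/4}(X_0)$ a graph with H\"older continuous space normal.
\end{theorem}

\begin{lemma}\label{compact}
A sequence of solutions that is locally bounded and locally uniformly Lipschitz has a subsequence converging to a solution. The convergence is locally uniform for $u_k$, strong in $L^2_{\rm loc}$ for $\nabla u_k$ and $\chi_k$, and weak in $L^2_{\rm loc}$ for $\partial_tu_k$.
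\end{lemma}
\begin{proof}
Taking a square for $\varphi$ in \eqref{E} bounds $\partial_tu_k$ in $L^2_{\rm loc}$. The limit $u$ is caloric where it is positive, so it satisfies \eqref{O}. Hence $\nabla u_k$ converges strongly.

If $\tilde u$ is a mollification of $u_k$, then
$$2\dv(\nabla\tilde u\otimes\nabla\tilde u)-\nabla|\nabla\tilde u|^2-2\tilde u_t\nabla\tilde u=2(\Delta\tilde u-\tilde u_t)\nabla\tilde u .$$
By \eqref{S} it follows that $|\nabla\chi_k|\le C(\Delta u_k-\partial_tu_k)$, a locally bounded sequence of measures. So a spatial mollification at scale $\delta$ changes $\chi_k$ by $O(\delta)$ in $L^1_{\rm loc}$. By \eqref{E}, the spatial mollifications of $|\nabla u_k|^2+\chi_k$ are for fixed $\delta$ locally bounded in $BV$ of space-time. Thus $\chi_k$ is precompact in $L^1_{\rm loc}$, and \eqref{S}, \eqref{E} pass to the limit.
\end{proof}

In particular \eqref{mon} is inherited by limits of rescalings of a limit. From \eqref{O} and the definition of $H$ we obtain
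\begin{equation}\label{Hprime}
rH'(r)=\langle u\Z u/\tau\rangle_r=2\big(\langle|\nabla u|^2\rangle_r-H(r)\big).
\end{equation}
At a zero $X$ of $u$ we define the {\em density} $\Theta(X)=\Psi_X(0+)$. By \eqref{mon} and \eqref{Hprime}, each blow-up limit $(U,\chi_U)$ at $X$ satisfies $\Z U=0$ in $\{t<0\}$, and $\Theta(X)=\langle\chi_U\rangle_1\le1$.

\begin{lemma}\label{clear}
Let $(u_k,\chi_k)$ be rescalings of a limit which converge to a solution $(U,\chi_U)$ in $\R^{n+1}$. If $U=\chi_U=0$ in an open set $O$, then $u_k=\chi_k=0$ on any given compact subset of $O$ for large $k$.
\end{lemma}
\begin{proof}
Let $K\subset O$ be compact, and let $K'\subset O$ be its closed $2\varrho$-neighborhood, with $\varrho$ small. For small fixed $\rho$ and large $k$ we have $\langle|\nabla u_k|^2+\chi_k\rangle_{Y,\rho}<1/2$ for all $Y\in K'$. So all zeros of $u_k$ in $K'$ have density less than $1/2$.

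Suppose that $u_k(x_1,t_1)>0$ at a point of $K$. Consider the region
$$\{|x-x_1|^2\le\varrho_1^2+(t-t_1)/2,\ t_1\le t\le t_1+\varrho^2\},$$
with $\varrho_1$ so small that $u_k>0$ on its base. At an earliest zero in this region, every blow-up limit would have $\chi=1$ in a half-space for $t<0$, and the density would be at least $1/2$. Hence $u_k>0$ in the whole region. For large $k$ this contradicts $\chi_k\to0$ in $L^1(K')$.

Thus $u_k=0$ on each compact subset of $O$ for large $k$. The claim for $\chi_k$ follows from Remark \ref{oneD}.
\end{proof}

\section{Inhomogeneous blow-up at a wedge}
Given a solution, put $\sigma=1$ where $u_n\ge0$ and $\sigma=-1$ elsewhere. For a caloric function $h$ we define
$$v=u-|h|,\qquad p=(p',p_n,p_t)=\sigma\D u-\D h,\qquad \E(u,h;O)=\int_Ov^2+|p|^2,$$
and we write $\bar p=(p',p_n)$. The {\em excess} $\E$ vanishes if $u=|h|$ and $h_n>0$.

In this section and the next, $\theta\in(0,1)$ is fixed and we make the following assumption.
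\begin{itemize}
\item[(A)] $(u_k,\chi_k)$ are uniformly Lipschitz solutions in open sets exhausting $\Omega$, and $0<\lambda_k\to0$. Each point of $\Omega$ has a neighborhood $O$ carrying caloric functions $h_k\to\theta x_n$ with $\E(u_k,h_k;O)=O(\lambda_k^2)$.
\end{itemize}
Then $u_k\to\theta|x_n|$ locally uniformly. We pass to subsequences freely, and we usually omit the index $k$.

\begin{lemma}\label{blowup}
For each open $O\Subset\Omega$ there are caloric functions $h=h_k$, converging smoothly to $\theta x_n$ near $\overline O$, such that $\int_O|p|^2=O(\lambda^2)$ and

{\rm i)} $v/\lambda\to0$ and $p/\lambda\to0$ locally uniformly in $\overline O\setminus\Pi$;

{\rm ii)} $\displaystyle\int_Ov^2+\int_{O\cap B}h^2=o(\lambda^2)$, where $B=\{\sigma\ne\sgn h\}$.
\end{lemma}
\begin{proof}
We work in a neighborhood of $\overline O$, which may shrink from step to step.

{\bf Step 1 (A single reference function).} Cover $\overline O$ by finitely many balls with functions $h^i$ as in (A). On the intersection of two balls, $\D(h^i-h^j)$ and $|h^i|-|h^j|$ are $O(\lambda)$ in $L^2$. Away from $\Pi$ the two functions have the same sign. Hence $h^i-h^j=O(\lambda)$, locally with all derivatives. Joining the $h^i$ by a partition of unity produces an error $O(\lambda)$ in the heat equation, again with all derivatives. We remove this error by a heat potential. The result is one caloric function $h\to\theta x_n$ with excess $O(\lambda^2)$.

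{\bf Step 2 (Linearization).} The field $\bar p$ is bounded, and $b\le C|\bar p|^2$. Set
$$S=\nabla u\otimes\nabla u-\nabla h\otimes\nabla h=\nabla h\otimes\bar p+\bar p\otimes\nabla h+\bar p\otimes\bar p .$$
Subtracting from \eqref{S} the same identity for $h$, we obtain
\begin{equation}\label{stress}
\nabla(\tr S-b)=2\dv S-2(h_t\bar p+p_t\nabla h+p_t\bar p).
\end{equation}
On compact sets disjoint from $\Pi$, the function $u$ is caloric and $\sigma=\sgn h=\sgn x_n$. There $(\sigma u-h)/\lambda$ converges smoothly to a caloric function $w$. The weak $L^2$-limit of $p/\lambda$ is the pointwise gradient $\D w$, so $w\in H^1$ on either side of $\Pi$.

Let $U=u^2-h^2=v(u+|h|)$. By \eqref{O}, $(\Delta-\partial_t)U=2\tr S$. Therefore
\begin{equation}\label{W21}
U/\lambda\text{ is bounded in }W^{2,1}_{2,\rm loc}.
\end{equation}
Its limit is $2\theta x_nw$, so $w+x_nw_n$ has the same trace from both sides of $\Pi$. The traces of $x_nw_n$ vanish because $w_n\in L^2$. Thus $w$ belongs to $H^1$ across $\Pi$.

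Now divide the $n$-th component of \eqref{stress} by $\lambda$. The terms quadratic in $p$, and $b$, disappear in the limit, and we obtain $\Delta w=w_t$. We replace $h$ by $h+\lambda w$. This gives i) and preserves \eqref{W21}.

{\bf Step 3 (Vertical segments).} Consider a small box centered on $\Pi$, and in it the vertical segment over $(x',t)$. Let $g(x',t)$ be the maximum of $|U_n|$ on the segment, and let $u_*(x',t)$ be the minimum of $u$. The minimum is attained at an interior point $z$. By \eqref{W21}, $u^2$ is $C^1$ on almost every segment, and $\int g^2\,dx'dt\le C\lambda^2$.

If $u_*>0$, then $u$ is positive and comparable to $u_*$ in a cylinder of radius $cu_*$ around $z$. Hence $|D^2u|\le C/u_*$ near $z$. As $u_n(z)=0$, we have $|p_n|\ge\theta/2$ on a piece of the segment of length $cu_*$. It follows that
$$\int u_*^2\,dx'dt\le\int u_*\,dx'dt\le C\lambda^2 .$$
Since $\partial_n(u^2)(z)=0$, we also have $|h(z)|\le Cg$. Therefore, on the whole segment,
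$$|v|(u+|h|)=|U|\le u_*^2+Cg^2+Cg|h| .$$
Because $|v|\le u+|h|$, this implies $|v|\le C(u_*+g)$.

On $B$ we have $h\,\partial_n(u^2)\le0$, and hence $|h|\le Cg$. So the integrals in ii), restricted to $\{|x_n|<\delta\}$, are at most $C\delta\lambda^2$. Outside this layer they are $o(\lambda^2)$ by i).
\end{proof}

\section{Scaling discrepancy and the neck measure}
With $h$ as in Lemma \ref{blowup}, the measures $\lambda^{-2}p\otimes p\,dx\,dt$ converge weakly to a measure concentrated on $\Pi$. Two admissible choices of $h$ differ by $o(\lambda)$, so a diagonal argument defines the limit in all of $\Omega$. We write
$$\lambda^{-2}p'\otimes p'\rightharpoonup{\bf M},\qquad\lambda^{-2}p_tp'\rightharpoonup{\bf j},\qquad\lambda^{-2}p_t^2\rightharpoonup{\bf d},$$
and we call $m=\tr{\bf M}$ the {\em neck measure}.

This measure cannot be removed by changing $h$. For any caloric functions $\tilde h_k$ in an open set $O\subset\Omega$,
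\begin{equation}\label{lower}
m(O)\le\liminf_{k\to\infty}\lambda_k^{-2}\int_O|\sigma\nabla u_k-\nabla\tilde h_k|^2 .
\end{equation}
Indeed, along a subsequence on which the right-hand side is bounded, the caloric function $\nabla(\tilde h-h)/\lambda$ is locally uniformly bounded. It therefore contributes nothing in a thin layer around $\Pi$.

\begin{proposition}\label{super}
Let $\phi\in C_0^\infty(\Omega\cap\Pi)$, $\zeta\in C_0^\infty(\Omega\cap\Pi;\R^{n-1})$ and $\varphi=\phi^2$. Then
\begin{equation}\label{neck}
\int(\varphi_t+\dv'\zeta)\,dm+\int D'\zeta:d{\bf M}+\int(\nabla'\varphi+\zeta)\cdot d{\bf j}+\int\varphi\,d{\bf d}\le0 .
\end{equation}
\end{proposition}
\begin{proof}
The terms of the equations that are linear in $v$ have size $\lambda$, while we are looking for an effect of size $\lambda^2$. We choose test functions for which the linear terms cancel exactly.

{\bf Step 1 (A quadratic form).} Let $\Phi\ge0$, $\xi$ and $\omega$ be smooth and compactly supported. Put $\kappa=\Phi_t+\dv\xi$ and $c=\Delta\omega+\omega_t$. Define a symmetric matrix $\A$ by
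$$\A(y,s)\cdot(y,s)=(\kappa-2\omega)|y|^2-2y\cdot D\xi\,y-2s\,y\cdot(\nabla\Phi+\xi)-2\Phi s^2,$$
and let $\Q(f)=\int\A\D f\cdot\D f+cf^2$. Adding \eqref{E} tested with $\Phi$, \eqref{S} tested with $\xi$ and \eqref{O} tested with $\omega$, we find
\begin{equation}\label{Qineq}
\Q(u)\ge\int b\kappa .
\end{equation}
For smooth $f$, integration by parts gives
$$\Q(f)=2\int(\Delta f-f_t)(\Phi f_t+\xi\cdot\nabla f+\omega f).$$
Suppose that
\begin{equation}\label{null}
\Phi h_t+\xi\cdot\nabla h+\omega h\equiv0,\qquad\A\D h=0\text{ on }\Gamma=\{h=0\}.
\end{equation}
By polarization, the first condition yields $\dv_{x,t}(\A\D h)=ch$. By the second, the associated bilinear form satisfies
$$\Q(|h|,f)=\int\sgn(h)\dv_{x,t}(f\A\D h)=0\quad\text{for all }f\in H^1 .$$
Consequently $\Q(u)=\Q(v)$.

Write $\A\D h=hY$ with $Y$ smooth. The divergence identity shows that $Y\cdot\D h=0$ on $\Gamma$, so $\A\D h\cdot\D h=O(h^2)$. Since $\D v=\sigma p+(\sigma-\sgn h)\D h$, we conclude that
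\begin{equation}\label{Qv}
\Q(u)=\int\A p\cdot p+O\Big(\int v^2+\int_B(|h||p|+h^2)\Big).
\end{equation}

{\bf Step 2 (Choice of test functions).} Let $\eta(x_n)$ be a cut-off function with small support that equals $1$ near $0$. Put $\phi^0=\phi\eta$ and
$$\Phi=(\phi^0+h\phi^1)^2,\qquad\phi^1=-\frac{\nabla\phi^0\cdot\nabla h+\phi^0h_t/2}{|\nabla h|^2},$$
so that $\nabla\Phi\cdot\nabla h+\Phi h_t=0$ on $\Gamma$. Regarding $\zeta$ as a vector in $\R^n$, set
$$\xi^0=\eta\zeta-\frac{\Phi h_t+\eta\zeta\cdot\nabla h}{|\nabla h|^2}\nabla h,\qquad\xi=\xi^0+h\xi^1,\qquad\omega=-\xi^1\cdot\nabla h .$$
For every choice of $\xi^1$, the first condition in \eqref{null} holds and the time component of $\A\D h$ vanishes on $\Gamma$. The space components vanish on $\Gamma$ provided that
\begin{multline*}
|\nabla h|^2\xi^1-2(\xi^1\cdot\nabla h)\nabla h\\
=(\Phi_t+\dv\xi^0)\nabla h-\big(D\xi^0+(D\xi^0)^T\big)\nabla h-(\nabla\Phi+\xi^0)h_t .
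\end{multline*}
The left-hand side is $|\nabla h|^2$ times a reflection of $\xi^1$. So we may define $\xi^1$ everywhere by this equation.

{\bf Step 3 (Passing to the limit).} All these functions converge smoothly as $k\to\infty$. With $\ell=\varphi_t+\dv'\zeta$, their limits near $\Pi$ are
$$\Phi=\varphi,\qquad\xi=(\zeta,-\ell x_n),\qquad\omega=\ell,\qquad\kappa=0 .$$
On $\Pi$ the limit of $\A$ is therefore given by
$$\A p\cdot p=-2\big[\ell|p'|^2+p'\cdot D'\zeta\,p'+p_t\,p'\cdot(\nabla'\varphi+\zeta)+\varphi p_t^2\big].$$
Since $b\le C|p|^2$ and the limit of $\kappa$ vanishes on $\Pi$, we have $\int b\kappa=o(\lambda^2)$. The error in \eqref{Qv} is $o(\lambda^2)$ by Lemma \ref{blowup}. Dividing \eqref{Qineq} by $\lambda^2$ gives \eqref{neck}.
\end{proof}

Take $\zeta=\nabla'\varphi$ in \eqref{neck} and use $2p_t\,p'\cdot\nabla'\varphi+\varphi p_t^2\ge-4(p'\cdot\nabla'\phi)^2$. We obtain
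\begin{equation}\label{L}
\int\LL\varphi\,dm\le0,\qquad\LL\varphi:=\varphi_t+\Delta'\varphi+\varphi\,\lambda_{\min}(D'^2\log\varphi),
\end{equation}
where $\lambda_{\min}$ is the least eigenvalue. Here $\varphi D'^2\log\varphi$ stands for $2\phi D'^2\phi-2\nabla'\phi\otimes\nabla'\phi$, so \eqref{L} extends to $\phi\in C^2_0$. Suppose that $\psi$ is the square of a $C^2$-function and that $\LL\psi\ge0$. Then \eqref{L} gives
\begin{equation}\label{growth}
\int(\vartheta^2)'(t)\,\psi\,dm\le0
\end{equation}
for every smooth $\vartheta(t)$ such that $\vartheta\psi$ has compact support in $\Omega\cap\Pi$. In other words, the $\psi$-weighted neck energy is non-decreasing in time.

\begin{lemma}\label{tests}
The following functions are squares of $C^2$-functions and satisfy $\LL\psi\ge0$.

{\rm a)} For $t<0$, $\tau=-t$ and $M\ge10$,
$$\psi=\tau^{-\gamma}\Big(1-\frac{|x'|^2}{M\tau}\Big)_+^q,\qquad q=\frac{M+2n}4+2,\qquad\gamma=\frac n2+\frac{n(n+4)}M .$$

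{\rm b)} For $t>0$, a unit vector $e\in\R^{n-1}$ and a suitable $\Lambda=\Lambda(n)>0$,
$$\psi=t^\Lambda\big(1-|x'/\sqrt t+2e|^2\big)_+^6 .$$
\end{lemma}
\begin{proof}
For $\psi=f(t)(1-z)_+^q$ with $z=|x'-y(t)|^2/a(t)^2$, we compute
$$\frac{\LL\psi}\psi=\frac{f'}f-\frac{qz_t}{1-z}+\frac{4q(q-2)z}{a^2(1-z)^2}-\frac{2qn}{a^2(1-z)} .$$
In case a) we have $z_t=z/\tau$ and $\gamma=2qn/M$, and the right-hand side equals $4q(q-2)z^2/(M\tau(1-z)^2)$. In case b) we have $|z_t|\le3/t$, and the right-hand side is non-negative for large $\Lambda$.
\end{proof}

The next result is the place where $\theta<1$ is essential.

\begin{proposition}\label{strong}
If $m=0$ in $\Omega$, then the functions of Lemma \ref{blowup} satisfy $\E(u,h;O')=o(\lambda^2)$ for every $O'\Subset O$.
\end{proposition}
\begin{proof}
If $m=0$, then ${\bf j}=0$, and \eqref{neck} yields ${\bf d}=0$. Thus $p'$ and $p_t$ are $o(\lambda)$ in $L^2_{\rm loc}(O)$. It remains to treat $p_n$.

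{\bf Step 1 (The volume of the holes).} Let $c_\theta=\frac12\min(\theta,1-\theta)^2$ and $\eta\in(0,1)$. We claim that there is $c_\eta>0$ such that the following holds for large $k$. If the mean of $b$ over a cylinder $Q_\rho(Y)\subset O$ with $\rho\le1$ is $\eta$, then the mean of $p_n^2$ over this cylinder is at least $c_\theta$, or that of $|p'|^2+p_t^2$ is at least $c_\eta$.

If not, we rescale to $Q_1$ and use Lemma \ref{compact}. The limit is a solution depending only on $x_n$, with $b\not\equiv0$. By Remark \ref{oneD} it satisfies $|u_n|\in\{0,1\}$ a.e. Hence $(|u_n|-\theta)^2\ge2c_\theta$, a contradiction.

Let $K\subset O$ be compact, and fix a small $\rho_0$. For a.e.\ $Y\in K\cap\{b=1\}$, choose the largest $\rho\le\rho_0$ for which the mean of $b$ over $Q_\rho(Y)$ is at least $\eta$. Since $\int_Ob\to0$, we have $\rho<\rho_0/5$ for large $k$. So this mean equals $\eta$, and the mean over $Q_{5\rho}(Y)$ is smaller. By Vitali's lemma,
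$$\int_Kb\le C\eta\Big(c_\theta^{-1}\,O(\lambda^2)+c_\eta^{-1}\,o(\lambda^2)\Big).$$
As $\eta$ is arbitrary and $b=b^2$, it follows that $b=o(\lambda)$ in $L^2_{\rm loc}(O)$.

{\bf Step 2 (The normal derivative).} Let $a=u_n^2-h_n^2$. Then $S=a\,e_n\otimes e_n+o(\lambda)$ in $L^2_{\rm loc}$. So \eqref{stress} shows that $\nabla a=o(\lambda)$ locally in $L^2_tH^{-1}_x$. The function $a/\lambda$ is bounded in $L^2$ and tends to zero locally uniformly off $\Pi$. It therefore tends to zero locally in $L^2_tH^{-1}_x$ as well.

Applying the inequality $\|f\|_{L^2}\le\|f\|_{H^{-1}}+\|\nabla f\|_{H^{-1}}$ to a cut-off of $a$, we obtain $a=o(\lambda)$ in $L^2_{\rm loc}$. Finally, $|p_n|=\big||u_n|-h_n\big|\le|a|/h_n$.
\end{proof}

\section{Decay to a wedge implies regularity}
\begin{theorem}\label{wedge}
Let $(u,\chi)$ be a solution in $B_1\times(-1,0)$ with $u$ Lipschitz. Let $\theta\in(0,1)$ and $\alpha_0>0$, and suppose that, as $r\to0$,
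$$u_{0,r}-\theta|x_n|=O(r^{\alpha_0})\quad\text{locally uniformly in }\{t<0\}.$$
Then there is $r_0>0$ such that $u=|h|$ in $\{|x|^2<-t<r_0^2\}$, where $h$ is caloric and $0<|\nabla h|<1$.
\end{theorem}
\begin{proof}
{\bf Step 1 (Decay of the excess).} Put $\alpha=\alpha_0/16$. We claim that for compact $K\subset\{t<0\}$,
\begin{equation}\label{initial}
\E(u_{0,r},\theta x_n;K)\le C_Kr^{4\alpha}.
\end{equation}
Let $d=r^{4\alpha}$. In $\{|x_n|>d\}$, interior estimates give $|p|\le Cd$. In the remaining layer $\bar p$ is bounded. Hence $\int_K|\bar p|^2\le Cd$, and $|\nabla u_{0,r}|^2+\chi_{0,r}$ differs from a constant by $O(d)$ in $L^1_{\rm loc}$. Now use \eqref{E} with $\varphi=\phi^2$, where $\phi_n=0$ near $\Pi$. Young's inequality gives $\int\varphi\,p_t^2\le Cd$, and \eqref{initial} follows.

{\bf Step 2 (A weighted supremum).} For a solution $u$ let
$$e(X,\rho)=\min\{\E(u_{X,\rho},h;Q_1):h\text{ caloric in }Q_1\}.$$
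The minimum is attained, since minimizing sequences are bounded in $H^1$. By scaling, $\rho^{n+4}e(X,\rho)$ is non-decreasing in $\rho$.

Fix $A\ge6$ so large that $n(n+4)/(A-2)^2<\alpha$. Let $P=2\Lambda+2n+8$, with $\Lambda$ from Lemma \ref{tests}. For $s\in[0,1]$ and $\tau=-t>0$ define
$$\delta_s(X)=\min\Big(A-s-\frac{|x|}{\sqrt\tau},\ \sqrt{(2-s-\tau)_+}\Big),\qquad\rho_s(X)=c_0\,\delta_s(X)\sqrt\tau,$$
and let $\Omega_s=\{\delta_s>0\}$. We take $c_0=c_0(A)$ so small that $\delta_s$ and $\tau$ vary at most by a factor $2$ on $Q_{2\rho_s(X)}(X)$. For $s'\le s$ and $X\in\Omega_s$ we have $\delta_{s'}(X)\ge\max(\delta_s(X),s-s')$.

With $e$ computed for $u_{0,r}$, set
$$F_r(s)=\sup_{X\in\Omega_s}\tau^{-\alpha}\,\delta_s(X)^P\,e(X,\rho_s(X)).$$
This function is non-increasing in $s$, and $F_r(0)\le Cr^{4\alpha}$ by \eqref{initial}.

It suffices to show that $F_r(1)=0$ for small $r$. Indeed, in that case $u_{0,r}=|h|$ and $\sigma\D u_{0,r}=\D h$ in each cylinder $Q_{\rho_1(X)}(X)$, for some caloric $h$. If $|x|^2<\tau<1/2$, then \eqref{initial} shows that $\nabla h$ is close to $\theta e_n$ in the cylinder of half the radius. So these local functions agree where they overlap, and the theorem follows.

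Suppose therefore that $F_{r_k}(1)>0$ for a sequence $r_k\to0$. We write $u^k=u_{0,r_k}$ and $F=F_{r_k}$.

{\bf Step 3 (Point selection).} Let $f=F^{1/(2P)}$ and $\mu=2f(0)$, so that $\mu\to0$. Choose $s=s_k$ at which $f(s)+\mu s$ is within $f(1)$ of its supremum over $[0,1]$. Then $s\ge1/2$, and
\begin{equation}\label{slide}
f(s')\le2f(s)+\mu(s-s')\quad\text{for }0\le s'\le s .
\end{equation}
Choose $X_k\in\Omega_s$ at which the expression defining $F(s)$ is at least $F(s)/2$. Put
$$\delta_k=\delta_s(X_k),\qquad\tau_k=-t_k,\qquad\lambda_k^2=e(X_k,\rho_s(X_k))>0 .$$
For all $Y\in\Omega_s$ we then have
\begin{equation}\label{maximal}
e(Y,\rho_s(Y))\le2\lambda_k^2\,\big(\tau(Y)/\tau_k\big)^\alpha\big(\delta_k/\delta_s(Y)\big)^P .
\end{equation}

We claim that $f(s)\le C_1\mu\delta_k$ with $C_1=6^4$. This is clear if $C_1\delta_k\ge1/2$. Otherwise let $s'=s-C_1\delta_k$. Then $\delta_{s'}(X_k)\ge C_1\delta_k$, and $P\ge2(n+4)$ implies $F(s')\ge C_1^{P/2}F(s)/2$. Hence $f(s')\ge3f(s)$, and the claim follows from \eqref{slide}.

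Now let $Y\in\Omega_s$ satisfy $\delta_s(Y)\ge c\delta_k$ for a fixed $c>0$. By the claim and \eqref{slide}, $f(s')\le C\mu\,\delta_{s'}(Y)$ for all $s'\le s$. Therefore
\begin{equation}\label{summable}
e\big(Y,c_0\delta\sqrt{\tau(Y)}\big)\le C\mu^{2P}\delta^P\quad\text{for }\delta_s(Y)\le\delta\le1/2 .
\end{equation}
In particular $\lambda_k\to0$ if $\delta_k\to0$. If $\delta_k$ stays away from zero, $\lambda_k\to0$ follows from $F(0)\to0$.

In each of these two cases we will rescale so that (A) holds, the cylinder $Q_{\rho_s(X_k)}(X_k)$ converges to a cylinder compactly contained in $\Omega$, and $m=0$. Proposition \ref{strong} then gives $e(X_k,\rho_s(X_k))=o(\lambda_k^2)$, which contradicts the definition of $\lambda_k$.

{\bf Step 4 (The case $\delta_k\ge c>0$).} Rescale $u^k$ about the origin by $\sqrt{\tau_k}$. The sets $\Omega_s$ converge to
$$\Omega=\{|x|<(A-s_\infty)\sqrt\tau,\ \tau<T\},\qquad T\in(1,\infty].$$
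By \eqref{maximal} and \eqref{initial}, the minimizers in the definition of $e$ satisfy (A).

Let $(A-2)^2\le M<(A-s_\infty)^2$. The set $\{|x'|^2\le M\tau,\ r^2\le\tau\le2r^2\}\cap\Pi$ is covered by boundedly many of our cylinders. By \eqref{lower} and \eqref{maximal}, its $m$-measure is at most $C_Mr^{n+2+2\alpha}$ for small $r$.

Apply \eqref{growth} with $\psi$ from Lemma \ref{tests} a). We let $\vartheta$ increase from $0$ to $1$ on a fixed compact interval $I\subset(-T,0)$, and decrease to $0$ on $(-2r^2,-r^2)$. Then
$$\int_{\{t\in I\}}(\vartheta^2)'\psi\,dm\le Cr^{n+2\alpha-2\gamma}.$$
By the choice of $A$ the right-hand side tends to $0$ as $r\to0$. Since $I$ and $M$ are arbitrary, $m=0$.

{\bf Step 5 (The case $\delta_k\to0$).} Let $\hat u_k$ be the rescaling of $u^k$ about $X_k$ by $\delta_k\sqrt{\tau_k}$. In the new variables $\delta_s/\delta_k$ converges locally uniformly to
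$$\hat\delta(X)=\min\Big(a_1-x\cdot\hat e,\ \sqrt{(a_2+\tau_\infty t)_+}\Big),\qquad a_1,a_2\in[1,\infty].$$
Here $\hat e=\lim x_k/|x_k|$ if $a_1<\infty$, and $\tau_\infty\ge1$ if $a_2<\infty$. Let $\Omega=\{\hat\delta>0\}$.

We first verify (A). Fix a point of $\Omega$, and let $Y$ be the corresponding point of $\Omega_s$. Let $h^j$ be the minimizer for $Q_{2^j\rho_s(Y)}(Y)$, written in the variables of $u^k$, for the scales covered by \eqref{summable}. The difference $\nabla h^j-\nabla h^{j+1}$ is caloric. On $Q_{2^{j-1}\rho_s(Y)}(Y)$ it is therefore bounded by $C$ times the square root of the two excesses. By \eqref{summable} these bounds have sum $o(1)$. At the largest scale, \eqref{initial} shows that the gradient is $\theta e_n+o(1)$. Hence $\nabla h^0\to\theta e_n$ uniformly on $Q_{\rho_s(Y)/2}(Y)$. It follows that $\sigma\nabla\hat u_k\to\theta e_n$ in $L^2_{\rm loc}(\Omega)$.

The sequence $\hat u_k(0)$ is bounded. Otherwise $\hat u_k$ would be positive and caloric in $Q_{2c_0}$, with $\partial_n\hat u_k\ne0$ in $Q_{c_0}$, and this would mean $\lambda_k=0$.

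So the local minimizers converge to functions $\theta x_n+{\rm const}$, and the constants agree on overlaps. Moreover $u^k(X_k)=O(\delta_k\sqrt{\tau_k})$, which by the hypothesis of the theorem forces $x_k\cdot e_n=o(\sqrt{\tau_k})$. Thus $\hat e\perp e_n$ if $a_1<\infty$. If $a_1=\infty$, we take any unit vector $\hat e\perp e_n$. The set $\Omega$ is invariant under vertical translations, and after such a translation (A) holds.

By \eqref{lower} and \eqref{maximal},
$$m\big(Q_{c_0\hat\delta(Y)/2}(Y)\big)\le C\hat\delta(Y)^{n+2-P}\quad\text{for all }Y\in\Omega .$$
Take $\psi$ from Lemma \ref{tests} b) with $e=\hat e$, and translate its vertex to any point $(y,t_0)\in\Omega\cap\Pi$. On its support $\hat\delta\ge\sqrt{t-t_0}$. Apply \eqref{growth} with $\vartheta$ increasing on a fixed compact interval $I\subset(t_0,\infty)$ and decreasing on $(t_0+T,t_0+2T)$. We obtain
$$\int_{\{t\in I\}}(\vartheta^2)'\psi\,dm\le CT^{\Lambda+(n-P)/2}\to0\quad\text{as }T\to\infty .$$
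The sets $\{\psi>0\}$ cover $\Omega\cap\Pi$, so $m=0$. This completes the proof.
\end{proof}

\section{Decay holds outside a set of dimension $n$}\label{decay}
From now on $(u,\chi)$ is a limit, and free boundary points are understood to have $t>0$. We begin with an elementary alternative.

\begin{lemma}\label{alternative}
There is $C_0=C_0(n)\ge1$ such that for $\eta\in(0,1)$ every set $S\subset Q_1$ has one of the following properties.

{\rm i)} $S$ can be covered by $C_0\eta^{-n}$ cylinders of radius $\eta$.

{\rm ii)} $S$ contains points $X,Y_0,\dots,Y_n$ such that each $Y_i$ is later than $X$ by at least $\eta^2$, and each $Y_i$ with $i\ge1$ has Euclidean distance at least $\eta^2$ from the affine span of $Y_0,\dots,Y_{i-1}$.
\end{lemma}
\begin{proof}
Choose $X$ within time $\eta^2$ of the infimum of $t$ on $S$. The points that are not later than $X$ by $\eta^2$ are covered by $C\eta^{-n}$ cylinders. If ii) fails, the other points lie within distance $\eta^2$ of an affine subspace of dimension $n-1$. This subspace contains $n-2$ orthonormal spatial directions. Divide it into boxes of side $\eta$ in these directions and of side $\eta^2$ in the remaining one. Only $C\eta^{-n}$ boxes are needed, and the $\eta^2$-neighborhood of each lies in a cylinder of radius $C\eta$.
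\end{proof}

We call a subset of $Q_r(X_0)$ {\em $\eta$-thin} if its rescaling to $Q_1$ has property i).

Let ${\mathcal T}$ be the set of free boundary points of density $1$. At such a point $\Psi\ge1$. Also $H>0$, because otherwise the subcaloric function $u$ would vanish from an earlier time on. Set
$$N(r)=\frac{\Psi(r)-1}{H(r)}\ge0,\qquad\nu(r)=\frac{\langle b\rangle_r}{H(r)} .$$
By \eqref{Hprime},
\begin{equation}\label{logH}
rH'=\langle u\Z u/\tau\rangle=2(N+\nu)H,\qquad\langle|\nabla u|^2\rangle\ge H .
\end{equation}
Together with \eqref{mon} this gives $rN'\ge H^{-1}\langle(\Z u-Nu)^2/\tau\rangle+2N\nu$. Using the Cauchy--Schwarz inequality, we arrive at the frequency formula
\begin{equation}\label{freq}
rN'\ge H^{-1}\langle(\Z u-Nu)^2/\tau\rangle\ge2\nu^2 .
\end{equation}

We need one more identity. Take the center to be the origin, and write $Zu=\Z u+u$. Testing \eqref{S} with $\xi=x_nGe_n$ times a function of $t$, and using \eqref{Hprime}, we have
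$$\Big\langle(|\nabla u|^2-b)\Big(1-\frac{x_n^2}{2\tau}\Big)-2u_n^2+\frac{x_nu_nZu}\tau\Big\rangle=0,\qquad\Big\langle2|\nabla u|^2-\frac{uZu}\tau\Big\rangle=0 .$$
Subtracting both from $\Psi-1=\langle|\nabla u|^2-b-u^2/2\tau\rangle$ yields
\begin{equation}\label{key}
\Psi-1+\Big\langle\frac{(\Z u)^2+x_n^2b}{2\tau}+2|\nabla'u|^2\Big\rangle=\Big\langle\frac{(x'\cdot\nabla'u+2tu_t)^2+x_n^2|\nabla'u|^2}{2\tau}\Big\rangle .
\end{equation}

\begin{lemma}\label{pinch}
Given $\eta\in(0,1)$ and $N_0>0$, there is $\delta\in(0,1)$ with the following property. Let $0<N_*\le N_0$. Suppose that every point $Y$ of a set $S\subset{\mathcal T}\cap Q_r(X_0)$ satisfies
$$N_*\le N_Y(\rho)\le(1+\delta)N_*\quad\text{for }r\le\rho\le30r .$$
Then $S$ is $\eta$-thin.
\end{lemma}
\begin{proof}
Let $r=1$. Suppose that Lemma \ref{alternative} ii) holds, with $X=0$ and $Y_i=(y_i,s_i)$. Put $H=H_X(3)$, $I=(-40,-4)$ and $\varsigma=(\delta N_*)^{1/2}$. Constants may depend on $n$, $\eta$ and $N_0$.

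{\bf Step 1 (Changing the center).} By \eqref{logH} and \eqref{freq}, $H_X(30)\le CH$. For $t\in(-196,0)$ we bound the subcaloric function $u$ by the caloric extension of its values at times in $(-3600,-900)$. The Cauchy--Schwarz inequality then gives $u(x,t)^2\le CHe^{|x|^2/1800}$. Hence $H_{Y_i}(7)\le CH$.

Let $\|f\|^2=\int_{\R^n\times I}f^2G_X$. Since $s_i\ge\eta^2$, for every polynomial $R(x)$ we have $R^2G_X\le C_RG_{Y_i}$ on $\R^n\times I$. Call $f$ {\em negligible} if $\|Rf\|\le C_R\,\varsigma\sqrt H$ for all polynomials $R$.

Integrating \eqref{freq} at $Y_i$ over $1<\rho<7$ shows that $\Z_{Y_i}u-N_*u$ is negligible. Integrating \eqref{Hprime} in the same way gives $\|Ru\|+\|R\nabla u\|\le C_R\sqrt H$. Solving for $u_t$ in $\Z_{Y_0}u$, we also get $\|Ru_t\|\le C_R\sqrt H$.

{\bf Step 2 (Almost invariance).} The differences $(y_i-y_0)\cdot\nabla u+2(s_i-s_0)u_t$ are negligible. The $n$ vectors $(y_i-y_0,2(s_i-s_0))$ are quantitatively independent. After a spatial rotation their span has a unit normal $(ae_n,a_0)$ with $a\ge0$. Then $\nabla'u$ and $au_t-a_0u_n$ are negligible.

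Since $\|\nabla u\|^2\ge cH$ by \eqref{logH}, we must have $a\ge c$ when $\delta$ is small. So $u_t-Vu_n$ is negligible, where $V=a_0/a$ is bounded.

We claim that $|V|\le C\varsigma$. Consider the test functions $RG_X$, where $R$ is a polynomial in $x$ with coefficients in $C_0^\infty(I)$. Write $f\approx0$ if $|\int fRG_X|\le C_R\,\varsigma H$ for all of them. This relation is preserved by differential operators with bounded polynomial coefficients. Let $U=u^2$ and
$$L_1=\partial_t-V\partial_n,\qquad L_2=(x-y_0)\cdot\nabla+2(t-s_0)\partial_t-2-2N_* .$$
Then $\nabla'U\approx0$, $L_1U\approx0$ and $L_2U\approx0$. The commutator is $[L_1,L_2]=2\partial_t-V\partial_n$. Therefore $U_t\approx0$ and $VU_n\approx0$. By \eqref{O},
$$2V|\nabla u|^2=V(\Delta U-U_t)\approx0 .$$
Choosing for $R$ a non-negative function of $t$ that equals $1$ on $(-36,-9)$ proves the claim.

Thus $u_t$ is negligible as well. Now \eqref{key} at scale $3$ gives
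$$N_*H\le\Psi_X(3)-1\le C\varsigma^2H=C\delta N_*H,$$
which is impossible for small $\delta$.
\end{proof}

\begin{proposition}\label{rate}
For all $X\in{\mathcal T}$ outside a set of dimension at most $n$, there are $\theta\in(0,1]$, a unit vector $e$ and $\alpha_0>0$ such that $u_{X,r}-\theta|x\cdot e|=O(r^{\alpha_0})$ locally uniformly in $\{t<0\}$.
\end{proposition}
\begin{proof}
Call $X\in{\mathcal T}$ {\em fast} if $N_X(r)=O(r^\alpha)$ for some $\alpha>0$, and {\em slow} otherwise.

{\bf Step 1 (Slow points).} It suffices to consider the slow points in a small cylinder $Q_{r_0}(X_0)$ that satisfy $N_X(30r_0)\le N_0$. Fix $\eta\le1/30$ and $\epsilon\in(0,1)$, take $\delta$ from Lemma \ref{pinch}, and let $r_j=\eta^jr_0$. Define integers $0\le l_0\le l_1\le\dots$ by
$$(1+\delta)^{-l_j-1}N_0<N_X(30r_j)\le(1+\delta)^{-l_j}N_0 .$$
A slow point satisfies $l_J\le\epsilon J$ for infinitely many $J$.

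For given $J$ there are at most $2\cdot4^J$ such sequences $(l_0,\dots,l_J)$. We cover the points with a given sequence inductively. If $l_j=l_{j+1}$, Lemma \ref{pinch} replaces each cylinder of radius $r_j$ by $C_0\eta^{-n}$ cylinders of radius $r_{j+1}$. At the other steps, of which there are at most $\epsilon J$, we use $C\eta^{-n-2}$ cylinders.

So the points with $l_J\le\epsilon J$ are covered by $(C(n)\eta^{-n-2\epsilon})^J$ cylinders of radius $r_J$. The slow points therefore have dimension at most $n+2\epsilon+\log C(n)/\log(1/\eta)$. Now let $\epsilon,\eta\to0$.

{\bf Step 2 (Fast points).} By \eqref{freq}, $\int_r^{2r}\nu^2\,d\rho/\rho=O(r^\alpha)$. Hence $\int_0(N+\nu)\,d\rho/\rho<\infty$, and $H(0+)>0$ by \eqref{logH}. Moreover $\Psi-1=O(r^\alpha)$.

Since $r\partial_ru_{X,r}=\Z u_{X,r}$, inequality \eqref{mon} shows that $u_{X,r}$ converges in $L^2_{\rm loc}(\{t<0\})$ at the rate $r^{\alpha/2}$. By the Lipschitz bound it converges locally uniformly at the rate $r^{\alpha/(n+4)}$. The limit $U$ is self-similar and not identically zero, and $\chi_U\equiv1$ in $\{t<0\}$.

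The function $U$ has a zero $Y=(y,s)$ with $s<0$. Otherwise it would be an ancient caloric function with bounded gradient, hence affine, hence zero. Any such zero has density $1$, and $\Psi_Y(r)\to\Psi_0=1$ as $r\to\infty$. So \eqref{mon} gives $\Z_YU=0$, that is, $y\cdot\nabla U+2sU_t=0$ for $t<s$. The two terms have different homogeneity, so both vanish in $\{t<0\}$.

Thus $U$ is independent of $t$, and its zero set is a linear subspace along which $U$ is invariant. A subspace of codimension two or more would be removable, so the zero set is a hyperplane. By Remark \ref{oneD}, $U=\theta|x\cdot e|$. Finally $\theta\le1$ by Theorem \ref{known} b).
\end{proof}

\section{Partial regularity}
Let ${\mathcal R}$ be the set of free boundary points near which $\partial\{u>0\}$ is a graph with H\"older continuous space normal, with $u=0$ on one side. Let ${\mathcal W}$ be the set of free boundary points near which $u=|h|$ for a caloric function $h$ with $0<|\nabla h|<1$. Both sets are relatively open, so the {\em singular set}
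$$\Sigma=\partial\{u>0\}\setminus({\mathcal R}\cup{\mathcal W})$$
is closed in $\R^n\times(0,\infty)$. Let $\Sigma_1$ be the set of points $X$ at which $u_{X,r}\to|x\cdot e|$ in $\{t<0\}$ for some unit vector $e$.

\begin{proposition}\label{lowdensity}
The set $\Sigma\setminus{\mathcal T}$ has dimension at most $n$.
\end{proposition}
\begin{proof}
Fix $\eta,\epsilon\in(0,1)$ and a compact set $K\subset\{t>0\}$. We claim that there is $\delta>0$ with the following property. If $r\le\delta$, if $\Theta_*\le1-\epsilon$, and if $S\subset\Sigma\cap K\cap Q_r(X_0)$ satisfies
$$\Theta_*\le\Psi_Y(\rho)\le\Theta_*+\delta\quad\text{for all }Y\in S\text{ and }0<\rho\le r/\delta,$$
then $S$ is $\eta$-thin.

The claim implies the proposition. Indeed, $\Sigma\cap K\cap\{\Theta\le1-\epsilon\}$ is a countable union of sets to which the claim applies at all small scales. Each of them has dimension at most $n+\log C_0/\log(1/\eta)$.

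Suppose that the claim fails for a sequence $\delta_k\to0$. Take points $X^k,Y_0^k,\dots,Y_n^k$ as in Lemma \ref{alternative} ii), and rescale about $X^k$ by $r_k$. We obtain solutions $(u_k,\chi_k)$ converging to $(U,\chi_U)$, and limit points $Y_i=(y_i,s_i)$ with $t_*=\min s_i\ge\eta^2$. At each $Y_i$ the function $\Psi$ of the limit is a constant less than $1$.

By \eqref{mon}, $\Z_{Y_i}U=0$ in $\{t<t_*\}$. Taking differences, and then commutators with $\Z_{Y_0}$, we find there
$$(y_i-y_0)\cdot\nabla U=0,\qquad(s_i-s_0)U_t=0 .$$
If all $s_i$ coincide, then $U$ is a multiple of $\sqrt{s_0-t}$. As it is caloric where positive, it is zero. Otherwise $U$ is independent of $t$ and depends on only one space variable.

Since $\Psi<1$, Remark \ref{oneD} leaves two possibilities in $\{t<t_*\}$. Either $U=\chi_U=0$, or $U=((y_0-x)\cdot e)^+$ and $\chi_U$ is the characteristic function of $\{U>0\}$.

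The origin is a free boundary point of $u_k$. By Lemma \ref{clear} the first possibility is therefore excluded, and in the second $y_0\cdot e=0$. Let $\rho=\eta/4$. In $Q_{2\rho}$ we have $u_k=\chi_k=0$ for $x\cdot e>o(1)$, by Lemma \ref{clear}, and $u_k>0$ for $x\cdot e<-o(1)$. So $u_k$ has a free boundary point $(z_ke,\rho^2)$ with $z_k\to0$. By Theorem \ref{known} b), $|\nabla u_k|\le1+o(1)$ in $Q_{2\rho}$. Theorem \ref{known} c), applied in $Q_\rho(z_ke,0)$, now gives $X^k\in{\mathcal R}$ for large $k$. This contradicts $X^k\in\Sigma$.
\end{proof}

\begin{theorem}\label{main}
Let $(u,\chi)$ be any limit of \eqref{perturb}, with compactly supported Lipschitz initial datum $u^0$. Then
$$\dim(\Sigma\setminus\Sigma_1)\le n\qquad\text{and}\qquad\Sigma_1\subset\{t<\|u^0\|_\infty^2\}.$$
If $|\nabla u^0|\le1$, then $\Sigma_1$ is empty, and the closed set $\Sigma$ has parabolic Hausdorff dimension at most $n$.
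\end{theorem}
\begin{proof}
{\bf Step 1 (The dimension bound).} By Propositions \ref{lowdensity} and \ref{rate}, it remains to consider the points $X=(x,t)\in\Sigma$ at which $u$ converges at a power rate to a wedge of slope $\theta\in(0,1)$. By Theorem \ref{wedge}, each of them belongs for some $j$ to the set
$$S_j=\Big\{(x,t)\in\Sigma:\ \Sigma\cap\{(y,s):|y-x|^2<t-s<1/j\}=\emptyset\Big\}.$$
Two points of $S_j$ with $|t-s|<1/j$ satisfy $|t-s|\le|x-y|^2$. So $S_j$ is locally a Lipschitz image of a subset of $\R^n$, and $\dim S_j\le n$.

{\bf Step 2 (Points of slope one).} Let $X_0\in\Sigma_1$. Then $X_0\in{\mathcal T}$ and $H(0+)=1$. By \eqref{logH},
\begin{equation}\label{slopeone}
\langle|\nabla u|^2\rangle_r\ge H(r)\ge1\quad\text{for }4r^2<t_0 .
\end{equation}
On the other hand $H(r)\le\|u^0\|_\infty^2\log4/(6r^2)$. Letting $4r^2\to t_0$ gives $t_0<\|u^0\|_\infty^2$.

If $|\nabla u|\le1$, then \eqref{slopeone} forces $|\nabla u|=1$ a.e.\ in a horizontal layer. This is impossible because $\nabla u\in L^2$. So $\Sigma_1$ is empty in that case.

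{\bf Step 3 (The gradient bound).} It remains to show that $|\nabla u^0|\le1$ implies $|\nabla u|\le1$. Let $g=(|\nabla u|-1)^+$ in $\{u>0\}$ and $g=0$ elsewhere. By Theorem \ref{known} b), $g$ is continuous for $t>0$. It is therefore a bounded subcaloric function.

If $u^0(x_0)>0$, then $u$ is caloric near $(x_0,0)$, and $g\to0$ at that point. If $u^0(x_0)=0$ and $u^0$ is differentiable at $x_0$, then $u\le e^{t\Delta}u^0=o(r)$ in $B_{2r}(x_0)\times(0,r^2)$. By \eqref{O}, the mean of $|\nabla u|^2$ over $B_r(x_0)\times(0,r^2)$ then tends to $0$.

So for a.e.\ $x_0$ the mean of $g$ over $B_r(x_0)\times(0,r^2)$ tends to $0$. Integrating in $x_0$, we see that $r^{-2}\int_0^{r^2}g(\cdot,t)\,dt\to0$ in $L^1_{\rm loc}(\R^n)$. Comparison with the heat kernel yields $g\equiv0$.
\end{proof}

\begin{corollary}\label{slices}
Let $|\nabla u^0|\le1$. For almost every $t>0$, the time slice of $\partial\{u>0\}$ is a $C^{1,\alpha}$-hypersurface outside a closed set of Hausdorff dimension at most $n-2$.
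\end{corollary}
\begin{proof}
Let $d>n$. By Theorem \ref{main}, $\Sigma$ has covers by cylinders with $\sum r_i^d$ arbitrarily small. A cylinder of radius $r_i$ meets the time slices in a set of times of length $2r_i^2$. By Fatou's lemma, almost every slice of $\Sigma$ has vanishing ${\mathcal H}^{d-2}$-measure. Now let $d\to n$ along a sequence.
\end{proof}

\begin{remark}\label{sharp}
Both limitations in Theorem \ref{main} are necessary in the class of local solutions of Definition \ref{solution}.

a) The pair $(|x_1x_2|,1)$ is a solution in $Q_{1/2}$. Its singular set $\{x_1=x_2=0\}$ has dimension $n$. Stationary degenerate points also occur in local limits of \eqref{perturb}; see \cite{WZ}.

b) Let $K\subset\R$ be compact, nowhere dense and of positive measure. Let
$$\|a\|_\varrho=\sum_j\varrho^j\sup|a^{(j)}|/(j!)^2 .$$
By summing Gevrey bump functions we find a small $g\ge0$ that vanishes exactly on $K$ and has $\|g'\|_1<\infty$. Define $a_0=0$, $a_1=1$ and $a_{j+2}=a_j'-g'a_{j+1}$.

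The norms are submultiplicative, and $\|a'\|_{\varrho'}\le C(\varrho-\varrho')^{-2}\|a\|_\varrho$ for $1/2\le\varrho'<\varrho\le1$. Each of the at most $2^j$ terms of $a_j$ contains at most $j/2$ differentiations. Hence $\|a_j\|_{1/2}\le(Cj)^j$, and $f(y,t)=\sum a_j(t)y^j/j!$ converges for small $y$.

The function $u=f((|x_n|-g(t))^+,t)$ is then near $\Pi$ the sum of two classical solutions of \eqref{bernoulli} with disjoint positivity sets. So $(u,\chi_{\{u>0\}})$ is a solution. The set $\Pi\cap\{t\in K\}$ has dimension $n+1$ and lies in $\Sigma\cap\Sigma_1$. The same example shows that Theorem \ref{wedge} is false for $\theta=1$.
\end{remark}

\end{document}
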